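\documentclass{epl}
\usepackage{amsmath,amssymb}

\title{Reptation and Arrest of a Newtonian Rod in a Glassy Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\pacs{05.20.Dd}{Kinetic theory}
\pacs{05.40.-a}{Fluctuation phenomena, random processes, noise, and Brownian motion}
\pacs{64.70.Pf}{Glass transitions}

\begin{document}

\maketitle

\begin{abstract}
We derive from Newton's equations the dynamics of a hard rod, of length $L$
and half-width $\sigma$, in a frozen 2d-fluid of point obstacles of density
$\rho$. For $\rho L^{2}\to\infty$ the transverse motion becomes an ergodic
polygonal billiard, and the axial velocity $u$ persists over distances at
least of order $1/\rho\sigma$. If also $\rho L\sigma\to0$, we prove that the
orientation diffuses with $D_{\rm R}=c\langle|u|\rangle/\rho^{2}L^{5}$, the
limit of long times being taken after that of high density. The constant $c$
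depends neither on the structure of the medium nor on the moment of inertia.
It satisfies $0<c<107$, and published simulations correspond to $c\approx84$.
Reptation does not survive at fixed width: once $\rho L\sigma$ exceeds a
constant, the rod is caged for all times.
\end{abstract}

A particle that bounces among fixed obstacles, the Lorentz gas, is the
standard model for fast motion in a host that does not relax. If the particle
is a rod whose length $L$ exceeds the distance between obstacles, its
neighbors enclose it in a tube, and it can turn only by sliding out of that
tube. From this picture Doi predicted that the rotational diffusion constant
$D_{\rm R}$ falls as the inverse square of the density $\rho$ \cite{doi}.
Approximate theories for Brownian rods followed \cite{teraoka}. Moreno and Kob
\cite{mk} simulated a Newtonian rod in a glassy 2d-array and described their
data by $D_{\rm R}\propto v/\rho^{2}L^{5}$, with $v$ a thermal velocity. They
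assumed a tube of width $\rho^{-1/2}$, and proposed that reptation keeps long
rods ergodic. For a needle of zero width among uncorrelated obstacles,
H\"ofling {\it et al.} \cite{h1} observed the same power law, but with a tube
of width $1/\rho L$ and an amplitude about eleven times larger. The
center-of-mass (CM) diffusion constant $D_{\rm CM}$ of this needle grows with
$\rho$, with an apparent exponent $0.8$ \cite{h2}. Such an enhancement was
conjectured by Frenkel and Maguire \cite{frenkel} and also occurs in Markovian
models \cite{nakai}. Thick rods, in contrast, become trapped in simulations at
high density \cite{tucker}.

These results rest on simulations, scaling arguments or closure
approximations, and we know of no derivation from the Newtonian dynamics. The
difficulty is that the rod hits the same few obstacles about $\rho L^{2}$
times before it leaves them, so that molecular chaos fails completely. In this
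Letter we treat these recollisions exactly. For a rod of half-width $\sigma$
the control parameters are $n=\rho L^{2}$ and $\eta=\rho L\sigma$. We prove
that for large $n$ the CM moves ballistically over distances of order $L/\eta$,
Eq.~(\ref{cm}). For large $n$ and small $\eta$ we prove the reptation law with
a universal amplitude, Eqs.~(\ref{cbound})--(\ref{DR}). For large $\eta$ we
prove that the rod is permanently caged, Eq.~(\ref{cage}). In the first two
results $n\to\infty$ at fixed $vt/L$, and long times are considered
afterwards; we do not prove that these limits can be exchanged. The third
result holds for all times.

The obstacles are points, and the rod consists of all points within a distance
$\sigma\ge0$ of a segment of length $L$, like the effective hard rod of
Ref.~\cite{mk}. It has mass $M$ and moment of inertia $\kappa^{2}ML^{2}$, with
$\kappa>0$ fixed. It flies freely between elastic, frictionless collisions. We
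write ${\bf R}=(x,y)$ for the CM, $\theta$ for the angle, $\omega=\dot\theta$,
and $u$, $w$ for the CM velocity along and across the axis. At energy $E$ the
vector $(u,w,\kappa L\omega)$ has length $v=(2E/M)^{1/2}$, and initially it is
uniformly distributed on this sphere. The rod starts at ${\bf R}=0$,
$\theta=0$, and the obstacles are conditioned to lie outside it. Brackets
denote the average over velocities and obstacles. We use units $M=L=v=1$, so
that $\rho=n$ and $\eta=n\sigma$. The rod is a billiard in its configuration
space, so its motion is almost surely defined and preserves the Liouville
measure \cite{cfs}. Hence the joint law of the velocity and the obstacles,
{\it seen from the rod}, does not depend on time. We refer to this as
stationarity.

As in Ref.~\cite{mk}, the array $\Phi$ of obstacles is an equilibrium
configuration of a fluid, frozen and dilated to the density $\rho$. We allow
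any homogeneous and isotropic Gibbs state, with activity $\zeta$ and repulsive
pair potential $U\ge0$ in thermal units, for which
$\Lambda=\exp[\zeta\int(1-e^{-U})]$ is finite. Dilation does not change
$\Lambda$. We assume that the $k$-point densities tend to $\rho^{k}$ when the
$k$ points move apart. This is trivial for $U=0$ and is a theorem at low
activity \cite{ruelle}; for dense soft disks it expresses that the medium is a
liquid. Before the conditioning, a Gibbs state obeys the identity \cite{nz}
\begin{equation}
\Big\langle\sum_{z\in\Phi}F(z,\Phi\setminus z)\Big\rangle
=\int dz\,\big\langle\lambda(z,\Phi)F(z,\Phi)\big\rangle ,
\qquad
\lambda=\zeta\, e^{-\sum_{z'\in\Phi}U(z-z')} .
\label{gnz}
\end{equation}
A state whose conditional intensity is at most $\zeta$ is dominated by the
Poisson process of density $\zeta$ \cite{gk}. In such a state, therefore,
$\zeta/\Lambda\le\langle\lambda\rangle\le\zeta$. Since
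$\rho=\langle\lambda\rangle$, we have $\lambda\le\Lambda\rho$. Let $N_{B}$ be
the number of obstacles in a bounded set $B$. By Eq.~(\ref{gnz}),
$d\ln\langle s^{N_{B}}\rangle/ds$ is the integral of $\langle\lambda\rangle$
over $B$ in the state reweighted by $s^{N_{B}}$. For $0<s\le1$ that state obeys
the same bounds, and integration over $s$ gives
\begin{equation}
e^{-\Lambda\rho|B|}\le{\rm Prob}(N_{B}=0)\le e^{-\rho|B|/\Lambda} .
\label{void}
\end{equation}

Now let $n\to\infty$ while $\eta$ tends to a finite limit, possibly zero.
Stretch the direction transverse to the rod by a factor $n$, and call $\Pi$ the
resulting set of obstacles $(X,Y)$. Its $k$-point densities are at most
$\Lambda^{k}$. They tend to one at distinct abscissae, because the distance
between obstacles is $n^{-1/2}$. Thus $\Pi$ converges in law to a Poisson
process of unit density, conditioned to avoid the rectangle $|X|<1/2$,
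$|Y|<\eta$. The structure of the glass drops out, since the obstacles that
confine a long rod are far from each other.

The rod stays in a bounded part of the stretched plane. To see this, let $H$ be
the smallest unstretched height for which each of the four boxes
$1/10\le\pm X\le1/5$, with ordinate between $0$ and $\pm H$, contains an
obstacle. By Eq.~(\ref{void}), $nH$ has an exponential tail, uniformly in $n$.
If $H\le1/5$, these four obstacles stay closer than $1/2$ to the CM during a
time $1/10$, so they cannot cross the axis. This forces $|\tan\theta|\le10H$
and $|y|\le2H$. If $H>1/5$, the bounded speed gives $|\theta|,|y|=O(H)$ as
well. Adding up such steps and using stationarity, we obtain for all $t$ and
$k$
\begin{equation}
\limsup_{n\to\infty}\Big\langle\sup_{s\le t}
\big(n|\theta(s)|+n|y(s)|\big)^{k}\Big\rangle<\infty .
\label{tight}
\end{equation}

We describe the axis of the rod by a line $\ell=(a,b)$, that is $Y=a+bX$, in
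the stretched frame. The {\it cell} $\mathcal C$ is the set of lines that pass
more than $\eta$ below all upper obstacles with $|X|<1/2$, and more than $\eta$
above all lower ones. It is almost surely a bounded convex polygon, with sides
$a+bX_{i}=Y_{i}\mp\eta$. Follow the motion for a time $\tau/n$, with $\tau$
fixed. The axial displacement and the rotation are $O(1/n)$. Up to such errors
the $X_{i}$ and $u$ are constant, and the point $(a,\kappa b)$ moves with
velocity $(w,\kappa\omega)$ in the time $nt$. A collision with obstacle $i$
conserves the length of this velocity and changes it by a multiple of
$(1,X_{i}/\kappa)$, which is normal to the corresponding side. The reflection
is therefore specular. Almost surely no obstacle sits at $|X|=1/2$, and the
limiting orbit has finitely many collisions, all transversal and away from the
vertices. Hence the true motion converges in law to the billiard in the polygon
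$\mathcal C$. Up to sign and multiples of $\pi$, its angles are differences of
the numbers $\arctan(X_{i}/\kappa)$. They are almost surely irrational
multiples of $\pi$.

The Poisson law is invariant under the shears $Y\to Y+a+bX$, which act as
translations on the lines. For any $F\ge0$ that is invariant under a joint
shear of its arguments, it follows that
\begin{equation}
\Big\langle\int d\ell\,F(\Pi,0,\ell)\Big\rangle
=\Big\langle\int d\ell\,F(\Pi,\ell,0)\Big\rangle .
\label{swap}
\end{equation}
Take $F(\Pi,\ell,\ell')=F_{0}(\Pi,\ell)\,{\bf 1}\{\ell'\in\mathcal
C(\ell)\}/|\mathcal C(\ell)|$, where $\mathcal C(\ell)$ is the cell of $\ell$.
This shows that, given the obstacles up to a shear, the rod is uniformly
distributed in its cell. The billiard thus starts from its invariant measure.

We need this billiard to be ergodic. For triangles with an irrational angle,
ergodicity was proved in Ref.~\cite{openai}, within the Fourier framework of
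Forni and Moll \cite{fm}. The following argument is that of
Ref.~\cite{openai}, in a shortened form which applies to any number of
vertices. Glue two copies of the polygon into a flat surface with cone points,
and let $r$ be the distance to these points. A bounded invariant function of
the billiard becomes a function $f$ of position and direction $\phi$ that is
invariant under the geodesic flow. In a flat chart, the derivatives along and
across the direction of motion are
$\partial_{\parallel}=e^{i\phi}\partial+e^{-i\phi}\bar\partial$ and
$\partial_{\perp}=i(e^{i\phi}\partial-e^{-i\phi}\bar\partial)$, with
$\partial,\bar\partial$ the Cauchy--Riemann operators. Let
$g=\sum g_{j}e^{ij\phi}$ and $h$ be bounded, Lipschitz in position, and zero
near the cone points. Integration by parts gives, for the $L^{2}$ products,
$(\partial g_{j},\partial h_{j})=(\bar\partial g_{j},\bar\partial h_{j})
=(\nabla g_{j},\nabla h_{j})/4$. Consequently
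\[
(\nabla g_{j-1},\nabla h_{j-1})-(\nabla g_{j+1},\nabla h_{j+1})
=2\big((\partial_{\parallel}g)_{j},-i(\partial_{\perp}h)_{j}\big)
+2\big(-i(\partial_{\perp}g)_{j},(\partial_{\parallel}h)_{j}\big).
\]
Summing over $j=J+1,J+3,\dots$ yields
\begin{equation}
|(\nabla g_{J},\nabla h_{J})|\le2\int\big(|\partial_{\parallel}g|\,
|\partial_{\perp}h|+|\partial_{\perp}g|\,|\partial_{\parallel}h|\big),
\label{energy}
\end{equation}
where the integral is over the surface and $|\cdot|$ in the integrand is the
$L^{2}$ norm in $\phi$.

Average $f$ with a smooth radial kernel over flat disks of radius $\epsilon$,
keeping the direction parallel. This is possible for $r>A\epsilon$, with $A$
depending only on the polygon. Multiply by a cutoff that rises from $0$ to $1$
between $r=A\epsilon$ and $2A\epsilon$, and call the result $g$. Both
derivatives of $g$ are $O(1/\epsilon)$, and $\partial_{\parallel}g$ vanishes
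for $r>2A\epsilon$. By Eq.~(\ref{energy}) with $h=g$, the norm
$\|\nabla g_{J}\|$ stays bounded as $\epsilon\to0$. Hence
$\nabla f_{J}\in L^{2}$. Moreover $\epsilon\|\partial_{\perp}g\|\to0$, a
property of the smoothing that is clear for smooth functions and extends to
$L^{2}$ by density. Next fix $\delta>0$. For the orbit $\gamma$ issued from a
given position and direction, define
\[
m=\inf_{t}\Big[\frac{r(\gamma(t))}{3A\epsilon}+\frac{\epsilon|t|}{\delta}\Big],
\qquad \psi=\min\{1,\max\{0,m-1\}\} .
\]
Then $\psi=0$ for $r\le3A\epsilon$, and
$|\partial_{\parallel}\psi|\le\epsilon/\delta$. Also
$|\partial_{\perp}\psi|\le1/3A\epsilon$, because an orbit segment shifted
sideways by $s$ either ends within $s$ of its former end point or passes
earlier within $s$ of a cone point. For $\psi<1$ the orbit must come within
$6A\epsilon$ of a cone point at a time $|t|<2\delta/\epsilon$. Sampling time in
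steps $\epsilon$ shows that this happens on a set of measure
$O(\delta+\epsilon^{2})$. As $\epsilon\to0$, the function $h=\psi g$ thus obeys
\[
\|h-f\|=O(\delta^{1/2}),\qquad
\|\partial_{\parallel}h\|=O(\epsilon\,\delta^{-1/2}),\qquad
\|\partial_{\perp}h\|=O(\delta^{1/2}/\epsilon).
\]
By Eq.~(\ref{energy}), $\limsup\|\nabla h_{J}\|$ is bounded independently of
$\delta$. The same equation gives $(\nabla g_{J},\nabla h_{J})\to0$, since
$\partial_{\parallel}g$ and $h$ have disjoint supports and
$\epsilon\|\partial_{\perp}g\|\to0$. On the support of $h$, $\nabla g_{J}$ is
the smoothed $\nabla f_{J}$ and converges to it in $L^{2}$. Hence
$(\nabla f_{J},\nabla h_{J})\to0$. If $\delta\to0$ slowly with $\epsilon$, then
$\nabla h_{J}$ converges weakly to $\nabla f_{J}$, and so $\nabla f_{J}=0$.
Transport around the cone point of a vertex with angle $\alpha$ multiplies
$f_{J}$ by $e^{\pm2iJ\alpha}$. For irrational $\alpha/\pi$ this forces
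$f_{J}=0$ for $J\neq0$, and $f$ is constant.

We shall use two consequences of the ergodic theorem. Let $p(Y)$ be the
fraction of the area of $\mathcal C$ in which the front end of the rod, at
height $a+b/2$, lies below $Y$. Let an overbar denote the time average over
$[0,\tau/n]$. The product $\omega w$ has zero mean over the directions of
$(w,\kappa\omega)$. Since $p$ is continuous, the convergence of time averages
to $p(Y)$ is uniform in $Y$. Therefore
\begin{equation}
\lim_{\tau\to\infty}\limsup_{n\to\infty}
\big\langle|\overline{\omega w}|\big\rangle=0,\qquad
\lim_{\tau\to\infty}\limsup_{n\to\infty}\Big\langle\sup_{Y}
\big|\overline{{\bf 1}\{a+b/2<Y\}}-p(Y)\big|\Big\rangle=0 .
\label{avg}
\end{equation}
By stationarity the same holds for an interval that starts at any other time.

We begin with the translational motion. In free flight $\dot u=\omega w$, and
collisions on the straight sides of the rod do not change $u$. Dividing $[0,t]$
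into intervals of length $\tau/n$ and applying Eq.~(\ref{avg}), we find that
$\int_{0}^{s}\omega w$ tends to zero in the mean, uniformly for $s\le t$. Only
collisions on the two caps remain. By Eq.~(\ref{gnz}), the density of obstacles
in contact with the rod is at most $\Lambda\rho$. The caps have total length
$2\pi\sigma$ and normal velocity at most $(1+1/4\kappa^{2})^{1/2}$. Their mean
collision rate is therefore $O(\eta)$, and each collision changes $u$ by at
most $2$. Together with Eq.~(\ref{tight}), this bounds the mean distance
between ${\bf R}(t)$ and $(u(0)t,0)$ by $O(\eta t^{2})+o(1)$. Since
$\langle u^{2}\rangle=1/3$, we obtain in physical units, for every fixed $vt/L$,
\begin{equation}
\limsup_{n\to\infty}\frac{\langle|u(t)-u(0)|\rangle}{v}\le K\rho\sigma vt,
\qquad
\limsup_{n\to\infty}\Big|\frac{\langle{\bf R}(t)^{2}\rangle}{v^{2}t^{2}}
-\frac13\Big|\le K\rho\sigma vt ,
\label{cm}
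\end{equation}
where $K$ depends only on $\Lambda$ and $\kappa$. At $t=1/6K\rho\sigma v$, the
time-dependent diffusivity $\langle{\bf R}^{2}\rangle/4t$ has thus reached at
least a fixed multiple of $v/\rho\sigma$. This exceeds the value for an
equivalent hard disk \cite{mk} by a factor of order $L/\sigma$, because only
the caps scatter the axial momentum. For $\sigma=0$ the time-dependent
diffusivity exceeds any multiple of $vL$ as $n\to\infty$. This proves the
enhancement of Refs.~\cite{frenkel,h2} at finite times, although it does not
determine its exponent.

For the rotational motion we let $\eta\to0$ as well, and first define the
limiting dynamics. Let $\Pi$ be Poisson. At the axial position $x$, the rod
labels the points in the window $|X-x|<1/2$ as upper or lower ones. The cell
$\mathcal C_{x}$ consists of all lines that induce the same labels, and
$\mathcal C_{0}$ contains the $X$ axis. As $x$ grows, points leave the window
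at the rear, and the cell may expand. Points also enter at the front and may
cut the cell in two. In that case one piece is kept, with probability
proportional to its area. We call this the {\it tube process}. It contains no
parameter. The four-obstacle argument above shows that only finitely many
points matter in each step of length $1/10$.

We now show that the Newtonian rod follows this process, with $x=ut$. By
symmetry take $u(0)>0$. With probability tending to one, there is no cap
collision in a given time interval and $\dot x=u(0)+o(1)$ uniformly. By
Eq.~(\ref{tight}), the stretched frame of the rod differs from the initial one
by a translation, a bounded shear and an error $o(1)$. Each obstacle in a
bounded box therefore passes along the rod once, and keeps its label while it
does so. For an entering obstacle $z=(X,Y)$, let $p(z)$ be the fraction of the
area of the current cell whose lines pass below $z$. Let $G(z)$ be a bounded
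continuous function of $z$, of $u(0)$, of the other obstacles in a bounded box,
and of the labels of those to the left of $z$. We require that $G$ vanish
unless $z$ lies in a compact part of $X>1/2$ and $u(0)$ exceeds a positive
constant. We claim that
\begin{equation}
\Big\langle\sum_{z\in\Pi}G(z)\big[{\bf 1}\{z\mbox{ is upper}\}-p(z)\big]
\Big\rangle\to0 .
\label{labels}
\end{equation}

Let $t_{X}$ be the time at which the foremost point of the rod reaches the
abscissa $X$. Up to this time the motion is the same with and without $z$. The
cap passes $X$ in a time $O(\sigma)$, during which the stretched axis moves by
$O(\eta)$. Except for a range of $Y$ of length $O(\eta)$, the label of $z$ is
thus fixed by the position of the axis at $t_{X}$. By Eq.~(\ref{gnz}), the left
side of Eq.~(\ref{labels}) equals, up to $o(1)$,
\[
\Big\langle\int dX\,dY\,W(X,Y)\,S(X,Y)\Big\rangle,\qquad
W=G\lambda/\rho,\quad S={\bf 1}\{a(t_{X})+b(t_{X})X<Y\}-p ,
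\]
where everything is evaluated on the trajectory {\it without} $z$. The bounded
weight $W$ changes by $o(1)$ in the integrated mean under shifts of $X$ by at
most $\tau/n$. For $G$ this holds because it jumps only where a label is added.
For $\lambda/\rho$ it holds because a bounded stationary field is continuous in
the mean, and $\tau/n$ is negligible against the distance $n^{-1/2}$ between
obstacles. We may therefore replace $S$ by its average over
$[X,X+u(0)\tau/n]$. Up to $o(1)$, this is the time average over
$[t_{X},t_{X}+\tau/n]$ that appears in the second part of Eq.~(\ref{avg}). The
exceptions are those $X$ for which a relevant obstacle enters or leaves during
this interval, and their total length tends to zero. Finally
$dX=(u(0)+o(1))\,dt$, so the remaining integral is a time integral, to which
stationarity applies. Letting $n\to\infty$ and then $\tau\to\infty$ proves
Eq.~(\ref{labels}).

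In any subsequential limit, $\Pi$ is Poisson and independent of $u$. Its points
are in general position, so the cells have positive area and depend
continuously on the labeled points. Equation~(\ref{labels}) then says that,
given $\Pi$, $u$ and the earlier labels, each new point is an upper one with
probability $p(z)$. This identifies the limit as the tube process. In
particular, any limit of $n\theta(t)$ is the slope of a line in
$\mathcal C_{ut}$.

It remains to show that the slope $\beta(x)$ of the centroid of
$\mathcal C_{x}$ diffuses. Give a sequence of cells the weight
$|\mathcal C_{0}|$ times its probability. The area changes only at entries and
exits, so that
\begin{equation}
|\mathcal C_{0}|\prod_{\rm entries}
\frac{|\mathcal C_{\rm after}|}{|\mathcal C_{\rm before}|}
=|\mathcal C_{x}|\prod_{\rm exits}
\frac{|\mathcal C_{\rm before}|}{|\mathcal C_{\rm after}|} .
\label{rev}
\end{equation}
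The right side is the weight of the same sequence traversed backwards. Apply
Eq.~(\ref{swap}) to the sum over sequences of this weight times a
shear-invariant observable, with $\ell$ and $\ell'$ spread uniformly over
$\mathcal C_{0}$ and $\mathcal C_{x}$. It shows that the process is stationary
up to shears, and that its reversal is the tube process running to the left.

Following the forward--backward decomposition of Lyons and Zheng \cite{lz},
write $\beta(x)-\beta(0)=\mathcal M+\mathcal M'$, where $\mathcal M$ sums the
jumps at entries and $\mathcal M'$ those at exits. The centroid of a cell is
the area-weighted mean of the centroids of its two pieces. Hence $\mathcal M$
is a martingale, and $\langle\mathcal M^{2}\rangle=qx$ with a constant $q$. By
reversal, $\mathcal M'$ has the same law up to sign. In a step of length
$1/10$, with $H$ now the stretched height, each jump is at most $20H$ and comes
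from a point within a height $O(H)$. The increments thus have all moments.
Burkholder's inequality bounds all moments of $\beta(x)/\sqrt x$ for $x\ge1$,
and the triangle inequality gives
\begin{equation}
\big\langle[\beta(x)-\beta(0)]^{2}\big\rangle\le4qx .
\label{upper}
\end{equation}

For integer $k$, let $\xi_{k}$ be the labeled points of the window at $x=k$,
recentered and seen from the centroid line. Let $\mu$ be their stationary law.
Consecutive windows are disjoint, so $\xi_{k}$ is a Markov chain. Let
$\ell_{k}$ be the centroid line at $k+1$ seen from the one at $k$. A sum over
the cells of the new window can be written as
$\int d\ell/|\mathcal C(\ell)|$. Given $\xi_{k}$, the pair
$(\xi_{k+1},\ell_{k})$ therefore has a density with respect to
$\mu\times d\ell$, namely the probability of choosing those labels divided by
the area of the new cell. This density is positive whenever the interiors of
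the old and the new cell meet. Indeed, all intermediate cells then contain the
intersection, and only finitely many choices are made. For any $\xi_{k}$ and
$\xi_{k+1}$ this happens for an open set of $\ell_{k}$. The chain thus has a
strictly positive transition density, and is Harris ergodic \cite{tierney}. So
is the chain of pairs $(\xi_{k+1},\ell_{k})$.

By a theorem of Chen \cite{chen}, the normalized sums of a centered,
square-integrable observable of a Harris ergodic chain have a Gaussian limit,
possibly degenerate, as soon as they are bounded in probability. The increments
of $\beta$ are centered by the symmetry $Y\to-Y$, and Eq.~(\ref{upper}) gives
the bound. Hence $\beta(x)/\sqrt x$ converges, with all its moments, to a
Gaussian. We call its variance $2c$. Given the whole sequence $\xi_{k}$, the
increments of $\beta$ are independent and have densities. Thus $2c$ is at least
their mean conditional variance, and $c>0$.

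The upper bound $c\le2q$ from Eq.~(\ref{upper}) can be made explicit. Let $V$
be the mean variance of $b$ over the cell. For a window of length $l$, the
area-preserving map $(X,Y)\to(X/l,lY)$ turns $V$ and $q$ into $Vl^{-4}$ and
$ql^{-5}$. Now lengthen the window at its front without removing points. At
each cut, the variance decreases on average by the mean squared jump of the
centroid. Therefore $-d(Vl^{-4})/dl=ql^{-5}$, that is $q=4V$.

Let $b_{+}>0>b_{-}$ be the extreme slopes in the cell of the $X$ axis. This
axis is uniform in its cell, and the centroid minimizes the mean squared
distance to it. Hence $V\le\langle(b_{+}+b_{-})^{2}\rangle/4$. The variables
$b_{+}$ and $-b_{-}$ have the same law and decrease when points are added. By
the Harris inequality for Poisson processes \cite{lp} they are positively
correlated, so $V\le{\rm Var}(b_{+})/2$. The steepest line of the cell crosses
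the axis at some $|s|<1/2$. It is characterized by passing through an upper
point at $X_{1}>s$ and a lower point at $X_{2}<s$, with no point in the area
$b(1/4+s^{2})$ between it and the axis. The Jacobian from the two heights to
$(b,s)$ is $b(X_{1}-X_{2})$. Integrating over $X_{1}$ and $X_{2}$, we find the
joint density of $b_{+}$ and $s$,
\begin{equation}
\tfrac12\big(\tfrac14-s^{2}\big)\,b\,
\exp\big[-b\big(\tfrac14+s^{2}\big)\big] .
\label{density}
\end{equation}
Elementary integration gives $\langle b_{+}\rangle=4+\pi$ and
$\langle b_{+}^{2}\rangle=40+12\pi$. Altogether,
\begin{equation}
0<c\le8V\le4(24+4\pi-\pi^{2})<107 .
\label{cbound}
\end{equation}

The limit of $n\theta(t)$ differs from $\beta(ut)$ by at most the range of
slopes in the cell. The law of this range does not depend on $t$, and it has
all moments. Equation~(\ref{tight}) allows us to pass to the limit in the
moments of $n\theta$. In physical units we conclude that, for every integer
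$k\ge1$,
\begin{equation}
\lim_{vt/L\to\infty}\;\lim_{n\to\infty,\;\eta\to0}\;
\frac{\langle\theta(t)^{2k}\rangle}
{\big\langle(2c|u|t/\rho^{2}L^{5})^{k}\big\rangle}=(2k-1)!! ,
\label{moments}
\end{equation}
where the inner limit may be read as an upper or as a lower limit. In
particular the rotational diffusion constant, defined from
$\langle\theta^{2}\rangle/2t$ in this order of limits, is
\begin{equation}
D_{\rm R}=\frac{c\,\langle|u|\rangle}{\rho^{2}L^{5}},\qquad
\langle|u|\rangle=\frac v2 .
\label{DR}
\end{equation}
The constant $c$ belongs to the tube process, so it depends neither on $\kappa$
nor on the medium. Each rod diffuses at a rate proportional to its own $|u|$.
For this reason the angle is not Gaussian in this regime:
$\langle\theta^{4}\rangle/3\langle\theta^{2}\rangle^{2}-1$ tends to $1/3$.

These results can be compared with published data without any fit.
Reference~\cite{h1} reports $D_{\rm R}\approx51\,v_{\rm rms}/\rho^{2}L^{5}$,
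with $v_{\rm rms}=(2/3)^{1/2}v$. This corresponds to $c\approx84$, and our upper
bound is less than $30\%$ higher. The same work finds a plateau of the
root-mean-square angle at about $5.2/n$. For two independent positions in one
cell we obtain $(2V)^{1/2}/n\le5.17/n$. The formula of Ref.~\cite{mk}, for
$\sigma\to0$ and with $\langle|u|\rangle=(2k_{\rm B}T/\pi M)^{1/2}$, amounts to
$c=3\pi^{2}/4\approx7.4$. By Eq.~(\ref{DR}), the glassy structure cannot
account for this difference in the limit of long thin rods. The mean angular
clearance of the tube is $2(4+\pi)/n$, rather than of order $n^{-1/2}$, and the
tube is renewed in a time of order $L/v$, rather than $nL/v$. These two
corrections cancel in the exponent, which explains why Ref.~\cite{mk} arrived
at the correct power law.

We finally show that reptation stops when $\eta$ is large. Let $0<\sigma\le1$;
we use only Eq.~(\ref{void}) and the continuity of the motion. Rods of
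different orientations can overlap heavily, which spoils a direct count of
paths. We therefore select a sparse subset of the path with the binary-tree
method of Sznitman and R\'ath \cite{rath}, and estimate overlaps as C\'ordoba
did for the Kakeya problem \cite{cordoba}. Identify $\theta$ with $\theta+\pi$.
Let $d$ be the shortest-path distance between rod positions for the line
element $|dx_{\parallel}|+(|dx_{\perp}|+|d\theta|)/\sigma$, which is invariant
under Euclidean motions. With $\varphi=\min(1,r\sigma)$, the ball of radius $r$
around the origin lies in the box
\[
|x|\le r,\qquad |y|\le r\sigma+r\varphi,\qquad |\theta|\le r\sigma .
\]
Conversely, each point of this box is reached at a cost below $8r$: shift
sideways by at most $r\sigma$, turn by $\varphi$, slide, turn back, slide, and
turn to $\theta$. Doubling $r$ multiplies the volume of the box by at most
$16$. Hence a ball of radius $40r$ contains at most $N$ points with mutual
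distances $\ge r$, where $N$ is an absolute constant. Put $r_{k}=10^{k}/4$, and
fix for each $k$ a maximal $r_{k}$-separated set of positions.

Call a position {\it $k$-open} if an obstacle-free path leads from a distance
$\le r_{k}$ to a distance $\ge3r_{k}$ from it. Take points of this path at the
distances $r_{k}$ and $3r_{k}$, and elements of the $(k-1)$-th set within
$r_{k-1}$ of them. These two elements are $(k-1)$-open, lie within $3.1r_{k}$
of the original position, and are at least $1.8r_{k}$ apart. Iteration produces
one of at most $N^{2^{k+1}}$ binary trees, whose $2^{k}$ leaves are $0$-open.
The leaves below a node of level $j$ lie within $4r_{j}$ of it. Two leaves whose
last common ancestor has level $j$ are thus at least
$1.8r_{j}-8r_{j-1}=r_{j}$ apart.

To each leaf attach the concentric, parallel rectangle of length $1/2$ and
width $\sigma$. Every rod within a distance $r_{0}=1/4$ of the leaf covers this
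rectangle, so it contains no obstacle. If two rectangles meet at an angle
$\alpha\le\pi/2$, then $d\le3/2+\alpha/\sigma$, and their overlap is at most
$\sigma^{2}/\sin\alpha$. For $d\ge r_{1}$ the overlap is thus at most
$4\sigma/d$. The overlaps of one rectangle with all of them, itself included,
add up to at most $\sigma/2+\sum_{j\ge1}2^{j-1}\,4\sigma/r_{j}=5\sigma/2$. By
the Cauchy--Schwarz inequality, their union has an area of at least
$2^{k}\sigma/10$. By Eq.~(\ref{void}), the origin is then $k$-open with
probability at most $(N^{2}e^{-\eta/10\Lambda})^{2^{k}}$. Conditioning on a free
initial position costs at most a factor $e^{6\Lambda\eta}$. For
$\eta\ge\eta_{2}=40\Lambda\ln N$, the probability that the rod ever reaches the
distance $3r_{k}$ is therefore at most
$\exp[-\eta(2^{k}/20\Lambda-6\Lambda)]$. Since $|{\bf R}|\le d$ and
$|\sin\theta|\le\sigma d$, it follows that
\begin{equation}
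\Big\langle\sup_{t}{\bf R}(t)^{2}\Big\rangle\le K'L^{2},\qquad
\Big\langle\sup_{t}\sin^{2}\theta(t)\Big\rangle\le K'\frac{\sigma^{2}}{L^{2}}
\qquad(\rho L\sigma\ge\eta_{2}),
\label{cage}
\end{equation}
with $K'$ depending only on $\Lambda$. Thus $D_{\rm CM}=0$, and for
$L\gg\sigma$ the orientation never decorrelates. At fixed $\rho$ and
$\sigma>0$, every sufficiently long rod is arrested, contrary to the ergodicity
proposed in Ref.~\cite{mk}.

The order of this threshold is sharp. Keep $\theta=0$ and tile the plane with
rectangles of size $(1+2\sigma)\times2\sigma$. The CM can move freely in a tile
if the $3\times3$ block around it is empty. In the dominating Poisson process
this has probability at least $e^{-54\Lambda\eta}$, and disjoint blocks are
independent. For $\eta$ below some $\eta_{1}(\Lambda)>0$, the Peierls argument
then gives an unbounded connected set of allowed positions. Geometric arrest
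therefore sets in at $\rho L\sigma$ of order one, at any aspect ratio.

Our results also suggest a reading of the violation of the
Stokes--Einstein--Debye relation found in Ref.~\cite{mk}. The following is an
extrapolation and not a proof. Suppose that at small $\eta$ the cap collisions
decorrelate $u$, so that $D_{\rm CM}\sim v/\rho\sigma$. Suppose also that
Eq.~(\ref{DR}) holds up to the rotational relaxation time
$\tau_{\rm R}=1/D_{\rm R}$. The scaled product $\rho D_{\rm CM}\tau_{\rm R}$ is
then of order $\rho^{2}L^{5}/\sigma$, which grows as $n^{5/2}$ at fixed $\rho$
and $\sigma$. This is close to the exponent $2.4$ that was fitted there and
left unexplained.

In summary, we have derived the tube model for a deterministic rod from its
equations of motion. The recollisions form an ergodic billiard that protects
the axial momentum, and the renewal of the tube gives the law
$D_{\rm R}=c\langle|u|\rangle/\rho^{2}L^{5}$ with the same $c$ in random and in
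glassy media. This mechanism is cut off by permanent caging when
$\rho L\sigma$ becomes large. The exact value of $c$, the exchange of the limits
of long time and high density, and the exponent of $D_{\rm CM}$ for a needle of
zero width remain open.

\end{document}
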